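# Exact Dynamic Exponent of the Two-Dimensional Lattice Coulomb Gas at Low Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the driven Metropolis dynamics of the $f=0$ lattice Coulomb gas on an $L\times L$ torus, a model of flux flow in a superconducting network. At every sufficiently low fixed temperature $T$, we prove that the linear conductivity is $L^{-z+o(1)}$ with
$$z=\frac1{\epsilon T}-2,$$
where $\epsilon$ is the fully renormalized dielectric constant. This establishes, for the linear response, the exponent conjectured by Minnhagen, Westman, Jonsson and Olsson. No scaling hypothesis or assumption about vortex mobility is used.

## I. INTRODUCTION

A finite superconducting network has a small linear resistance even below its Kosterlitz–Thouless (KT) transition. In the Coulomb gas description, this resistance is the conductivity $\sigma_L$ of the charges. Lee and Teitel [1] simulated the gas in a field $E$ and fitted the current to $J=EL^{-z}\Phi(EL)$. They found $z\simeq2$ at $T_{KT}$, and asked whether this value might be independent of pair unbinding.

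Two formulas extend $z=2$ to lower temperatures. The theory of Ambegaokar, Halperin, Nelson and Siggia (AHNS) [2] gives $J\sim E^a$ with $a=1+1/(2\epsilon T)$, so the scaling relation $a=z+1$ [3] suggests $z=1/(2\epsilon T)$. Minnhagen *et al.* [4] instead proposed $z=1/(\epsilon T)-2$. Simulations have supported each proposal, depending on regime and boundary conditions [5,6].

Andersson and Lidmar [7] reconciled these findings by a renormalization group matching argument. For periodic boundaries they obtained $\sigma_L\sim L^{4-z_0-1/\epsilon T}$. Their argument leaves the vortex mobility exponent $z_0$ undetermined, and for two XY dynamics they measured $z_0\simeq2.22$ and $1.77$.

The rigorous theory, from Fröhlich and Spencer [8] to recent work on scaling limits and multipoles [9,10], concerns equilibrium. To our knowledge, the exponent of $\sigma_L$ has not been proved at any temperature in the KT phase. Here we determine it at low temperature.

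Section II defines the model, states the theorem, and computes the screened cost of an unbound pair. Section III proves matching bounds on $\sigma_L$. Section IV discusses the result and its limits.

## II. THEORETICAL FRAMEWORK

### A. The driven lattice Coulomb gas

Configurations $n$ are integer charges on the torus, with zero total charge. Put
$$H(n)=\tfrac12(n,Vn),\qquad V=2\pi(-\Delta)^{-1},\qquad \mu(n)\propto e^{-\beta H(n)},\qquad \beta=1/T.$$
As in [1], a unit charge crosses the directed bond $e$, taking $n$ to $n^e$, at rate
$$c_E(n,e)=\min\{1,e^{-\beta[H(n^e)-H(n)-E\hat y_e]}\}.$$
Here $\hat y_e$ is the vertical displacement. If $\mu_E$ is the steady state, define
$$J=L^{-2}\sum_{n,e}\mu_Ec_E\hat y_e,\qquad \sigma_L=\lim_{E\to0}J/E.$$
The dielectric function is the usual one:
$$\epsilon_L^{-1}=1-\frac{2\pi\beta\langle|\hat n_{(k,0)}|^2\rangle}{L^2(2-2\cos k)},\qquad k=2\pi/L.$$

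**Theorem.** *There is $T_0>0$ such that, for every $0<T<T_0$, the limit $\epsilon=\lim\epsilon_L$ exists, $1-T^2\le1/\epsilon\le1$, and*
$$\lim_{L\to\infty}\frac{-\ln\sigma_L}{\ln L}=\frac1{\epsilon T}-2.$$

We use the variational form of the Green–Kubo formula (see [11]):
$$\sigma_L=\frac{\beta}{L^2}\inf_F\mathcal D(F),\qquad
\mathcal D(F)=\frac12\sum_{n,e}\mu c_0\,[\hat y_e+F(n^e)-F(n)]^2.\tag1$$

To verify it here, fix $L$. For $|E|\le1$, the drift of $H$ is at most $C_L-c_L\sqrt H$. Thus $\mu_E$ exists, has bounded mean $\sqrt H$, and tends to $\mu$. Put $F_E=-(\beta E)^{-1}\ln(\mu_E/\mu)$. Stationarity bounds its increments by $C_{L,E}(1+\sqrt H)$.

The net flux of a move is $\beta E\Lambda_E(\hat y+\nabla F_E)$, where $\Lambda_E$ is the logarithmic mean of the two opposing fluxes. This flux has zero divergence. Hence $L^2J/\beta E$ is the minimum of $\mathcal D$ with $\mu c_0$ replaced by $\Lambda_E$. Since $\Lambda_E\to\mu c_0$ in $\ell^1$, bounded test functions and Fatou's lemma give the two inequalities in (1).

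Bond fields carry the $\ell^2$ norm, and $P$ is the projection on divergence-free fields. For neutral $q$, let $\mathcal E_q$ be the gradient field with divergence $\sqrt{2\pi\beta}\,q$. Then $\beta H(q)=\frac12\|\mathcal E_q\|^2$. By Poisson summation, a Gaussian sum over a lattice is largest when centered. This gives
$$\langle e^{(\mathcal E_n,f)}\rangle\le e^{\|f\|^2/2}.\tag2$$

Throughout, $\beta$ is large and fixed and $L\to\infty$. Constants denoted $C$ are absolute in Section II B, and may depend on $\beta$ afterwards.

### B. Bound clusters and pair unbinding

We use a deterministic version of the multipole decomposition of [8]. Put $M=\beta^{40}$. A set $\rho$ of charges has mass $\ell=\sum_{x\in\rho}|n_x|$. Its *range* $s(\rho)$ is the least power of two that is at least
$$M\max(\operatorname{diam}\rho,\ e^{\sqrt\ell})^{3/2}.$$
In particular $\operatorname{diam}\rho\le s^{2/3}$ and $\ell\le\ln^2s$. A partition of the charges is *admissible* if its parts are neutral and
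$$\operatorname{dist}(\rho,\rho')\ge\min(s(\rho),s(\rho')).$$

**Lemma 1.** *There is a unique finest admissible partition.*

*Proof.* Given two admissible partitions, take a part of least range in either. It meets only one part of the other, since its diameter is less than its range. Deleting it leaves both partitions admissible. By induction, their common refinement has neutral parts. It also inherits the separation condition. ∎

Call the finest parts *clusters*. A cluster is *free* if $s>L$, and *bound* otherwise. At most one is free.

Clusters of bounded range are locally determined. Once smaller clusters are removed, those of range $s$ are the neutral sets of range $s$ at distance at least $s$ from the remaining charges.

Reversing the sign of one cluster preserves the partition. The class $G$ of $n$ under these reversals is its *geometry*.

Lemma 1 also applies to a pair $(n,n^e)$. We use the union of the supports, the mass $\sum\max(|n_x|,|n^e_x|)$, and neutrality in both configurations. The part containing $e$ is the *marked cluster*.

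A $t$-component is a component obtained by joining points at distance at most $t$. It is *removable* if it is neutral and has range at most $t$.

**Lemma 2.** *The following hold with $c=1/(C\ln\beta)$.*

*(a) Suppose $q$ has no removable $t$-component for $t<K\le L$. Let $k$ be its number of components just below $K$. Let $D=\sum\ln\lambda$, summed over the edge lengths $\lambda<K$ of a minimal spanning tree. Then*
$$H(q)\ge c(\ell+D+k\ln K).$$

*(b) Let $q$ be the restriction of $n$ to a marked cluster. Let $r$ be the length of a longest tree edge, and let $D=\sum\ln\lambda$ over all other edges. Then, uniformly,*
$$H(q)\ge\ln r+c(D+\ell)-o(\ln L).$$

*Proof.* We grow discs around the charges, in the spirit of [12]. Spread each charge over its unit square and interpolate each field component linearly. This preserves Gauss's law and does not increase the energy. The squares contribute at least $\frac18\sum q_x^2$.

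Consider discs of diameter $t$ around a $t$-component of tree length $\Lambda$. Their union has area at most $\pi t^2/4+t\Lambda$. The sectors under its boundary arcs are disjoint, so its perimeter is at most $\pi t+4\Lambda$. Gauss's law and Cauchy–Schwarz give
$$H\ge\frac{\|q\|_1}8+\frac I2,\qquad
I=\int_2^K\sum_{\rm charged}(1-2\Lambda/t)_+\frac{dt}t.$$
The terms $2\Lambda/t$ cost at most $2$ per tree edge. The total number of components has integral $k\ln K+D$ over $1<t<K$, with respect to $dt/t$. It remains to subtract the neutral components.

Call a component heavy if its mass exceeds $(\ln t)^2/100$. Heavy components contribute at most $20\ell$. A light neutral component with longest edge $\lambda$ exists only for
$$\lambda\le t<2M(\lambda t^{1/10})^{3/2}.$$
It therefore contributes at most $0.8\ln\lambda+2\ln2M$. Distinct components have distinct longest edges. Hence
$$I\ge k\ln K+D/5-C\ell\ln M.\tag3$$
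Averaging this with $I\ge0$ proves (a).

For (b), no component is removable below $K=r$, and $\|q\|_1\ge\ell-2$. The same count gives (3) with $k=2$. This suffices unless $D+\ell=O_\beta(\ln r)$. In that case we may assume $r$ is large.

Let $N(u)$ count the edges in $D$ with $\ln\lambda>u$. Since $\int N(u)\,du=D$, some $u\in[(\ln r)^{2/3},(\ln r)^{3/4}]$ has $uN(u)=o(\ln r)$. For $t>e^{2u}$ there are no heavy components, and every neutral one has $\ln\lambda>u$. Integrating over these $t$ gives
$$I\ge2\ln r-4u-N(u)(2u+C\ln M)-2\ell e^{-u}=2\ln r-o(\ln r).$$
Average this with (3), giving (3) a sufficiently small weight $1/(C\ln M)$. ∎

Encoding a connected set of charges by its spanning tree shows that, for an absolute $p_0$,
$$\sum_{q\ni0}e^{-p_0(D+\ell)}\le1\tag4$$
when $D$ includes all tree edges. Indeed, trees, charges and marks give at most $C^\ell$ choices, and the displacement sums converge.

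**Regions.** Suppose all clusters are bound, and put $R_i=s_i^{3/4}$. In order of increasing range, let $U_i$ be the $R_i$-neighborhood of $\rho_i$, together with all earlier regions within distance $3$ of that neighborhood.

Inductively, an absorbed region has $s_j\le R_i+3+2R_j$, so $R_j\le R_i/50$. Thus $U_i$ lies within $2R_i$ of $\rho_i$. Any two regions are nested or more than $3$ apart.

For a region $U$, consider fields on the bonds touching $U$.

- $P_U$ projects on those fields that are divergence-free everywhere.
- $\Pi_U$ projects on the *harmonic* fields: those annihilated by $P_U$ and divergence-free at the sites of $U$.
- $m_U$ is the field with $P_Um_U=0$ and divergence $\sqrt{2\pi\beta}\,n1_U$.

Write $m=\sum m_U$ and $\Pi=\sum\Pi_U$, summing over maximal regions. Then $\mathcal E_n=(1-P)m$. Let $\xi$ be a centered Gaussian field of covariance $P$, and define
$$W_U(A)=\ln\sum_{\text{signs in }U}e^{-\|m_U\|^2/2+(m_U,\Pi_UA)},$$
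$$W=\sum_UW_U,\qquad\Phi(a)=\ln\mathbb E\,e^{W(\xi+a)}.$$
Gaussian integration gives
$$\ln\mu(e^{(m,\Pi a)}\mid G)=\Phi(a)-\Phi(0).\tag5$$
Given $A=\xi+a$, the maximal regions are independent. This use of a real auxiliary field follows [13].

We need two facts, valid for any orthogonal projection $P$ when $0\le W''\le\chi<1$. First,
$$0\le\Phi''[v,v]\le\chi\|v\|^2\quad\text{if }Pv=0.\tag6$$
To see this, apply Prékopa's theorem [14] to the function
$$\tfrac12(1-\chi)\|\xi\|^2+\tfrac12\chi\|\xi+v\|^2-W(\xi+v+a),$$
which is jointly convex in $(\xi,v)$.

Second, let $\zeta_\tau$ consist of independent standard Ornstein–Uhlenbeck processes on the bonds. The stationary Langevin process for $A$ solves the contraction equation
$$A_\tau=a+P\zeta_\tau+P\int_{-\infty}^\tau e^{\tau'-\tau}W'(A_{\tau'})\,d\tau'.\tag7$$
Differentiating $\Phi'(a)=\mathbb EW'(A_0)$ gives the Helffer–Sjöstrand representation [15]
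$$\Phi''(a)v=\mathbb EW''(A_0)u_0,\qquad
u_\tau=v+P\int_{-\infty}^\tau e^{\tau'-\tau}W''(A_{\tau'})u_{\tau'}\,d\tau'.\tag8$$

**Lemma 3.** *For every region, $0\le W_U''\le\chi\Pi_U$, where $\chi=\beta^{-2}$.*

*Proof.* Induct on the range $s$ of the cluster $\rho$ that generates $U$. Let $b$ be its contribution to $m_U$. Form $\Phi$ from the maximal proper subregions, using $P_U$ in place of $P$. For harmonic $A$,
$$e^{W_U(A)}=e^{-\|b\|^2/2}\sum_\pm e^{\pm(b,A)+\Phi(A\mp b)}.$$
If $\chi'$ is the inductive bound, (6) gives, for harmonic $v$,
$$W_U''[v,v]\le\chi'\|v\|^2+\big(|(b,v)|+\sup|\Phi''[b,v]|\big)^2.$$

Fix $x\in\rho$ and put $w(z)=(s^{2/3}+|z-x|)^{1/2}$. If $f$ vanishes on a ball in $U$, then $P_Uf$ is divergence-free and curl-free there, so its components are discrete harmonic functions. The mean value estimate gives
$$\|1_kP_U1_l\|\le C2^{-|k-l|}$$
for dyadic annuli about $x$. Schur's test yields $\|wP_Uw^{-1}\|\le C$.

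The weight $w$ varies by less than a factor $2$ on each subregion. Thus the Neumann series for (8) converges in the weighted norm. Both terms in parentheses are consequently at most $C\|wb\|\|v/w\|$.

Pair the charges of $\rho$ by unit flows within distance $2s^{2/3}$ of $x$, each of energy $O(\ln s)$. Applying $1-P_U$ gives
$$\|wb\|^2\le C\beta s^{2/3}\ln^5s.$$
Harmonicity gives $\|v/w\|^2\le C\|v\|^2/R$. The inductive bound therefore increases by at most $C\beta s^{-1/12}\ln^5s$. The sum over dyadic $s\ge M$ is below $\beta^{-2}$. ∎

The same flows show that $\|m_U\|\le s^2$.

If $q$ is neutral and lies outside all regions, (5) and (6) imply
$$\sum_{n\in G}\mu(n+q)=\mu(G)e^{-\beta H(q)+\Phi(\mathcal E_q)-\Phi(0)}
\le\mu(G)e^{-(1-\chi)\beta H(q)}.\tag9$$
Here we used that $\Phi$ is even.

Apply (9) to the union $q$ of all clusters of range greater than $K$. Lemma 2(a) and (4) give $\langle e^k\rangle\le\exp(eL^2K^{-\beta c/2})$. By Jensen's inequality,
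$$\langle\#\{\rho:s(\rho)>K\}\rangle\le CL^2K^{-100},\qquad1\le K\le L.\tag{10}$$

### C. Dielectric response of the bound clusters

We now replace the bound $\chi$ by the exact susceptibility. This requires a law of large numbers that survives conditioning on polynomially rare events.

**Lemma 4.** *There is an ergodic local limit $\mu_\infty$ of $\mu$. For each bounded local $f$ and $\delta>0$, the average of its translates over a large $B\times B$ box differs from $\mu_\infty(f)$ by more than $\delta$ with probability at most $e^{-c(f,\delta)B^2}$, uniformly in $L\ge2B$.*

*Proof.* Poisson summation maps the gas to integer heights $\varphi$ with weight $e^{-\pi\|\nabla\varphi\|^2/\beta}$. We use Sheffield's large deviation and uniqueness theorems [16, Chs. 7–9]. For this height model with free boundary conditions, they give the asserted concentration for bounded local functions of $\nabla\varphi$, averaged over any fixed sublattice. The limit is the unique minimal gradient phase of slope zero.

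The torus marginal on a box is at most $C^B$ times the free measure. Indeed, the outside partition function is largest for constant boundary heights. That pattern is also the most likely one under the free measure. It has probability at least $C^{-B}$, because Gaussian domination confines the boundary gradients to $C^B$ patterns with probability $1/2$.

For bounded functions $f_i$ of the charges in nonadjacent boxes, Poisson summation gives $\langle\prod f_i\rangle=\langle\prod\tilde f_i\rangle_\varphi$, where
$$\tilde f=\frac{\sum_qf(q)e^{-\beta H_0(q)-i(q,\psi)}}{\sum_qe^{-\beta H_0(q)-i(q,\psi)}}.$$
Here $H_0$ is the Dirichlet Coulomb energy in the box, and $\psi$ is the harmonic extension of $2\pi\varphi$. The denominator is positive, continuous and periodic in $\psi$, so $\tilde f$ is bounded.

Split the translates of $f$ into finitely many nonadjacent families. Let $\bar f$ be the limiting mean of $\tilde f$. For a family of size $k$ and small $|t|$,
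$$\Big\langle\prod_i[1+t(f_i-\bar f)]\Big\rangle\le2e^{k(|t|\delta/2+Ct^2)}.$$
Markov's inequality proves the concentration. Together with tightness from (2), it implies convergence and ergodicity. ∎

Put $B=\lceil\ln^2L\rceil$, and let $j_R$ denote averaging over an $R\times R$ square. Call $n$ *typical* if every $B\times B$ box has two properties:

1. The frequencies of the first $k_L$ local patterns are within $1/k_L$ of their limits, where $k_L\to\infty$ sufficiently slowly.
2. The average of $|j_R\mathcal E_n|^2$ is at most $8/R^2$ for all $R\le\ln L$.

The probability $p_L$ of being atypical decays faster than every power of $L$. For the second property, use
$$\langle e^{\|X\mathcal E_n\|^2/4}\rangle\le e^{\operatorname{Tr}X^*X/2},\qquad\|X\|\le1,$$
which follows from (2) by Gaussian integration.

Fix $K_L\to\infty$ sufficiently slowly. A *frame* is either a geometry without a free cluster, or such a geometry with all signs frozen in maximal regions of range greater than $K_L$. In the latter case, form $\Phi$ from the remaining *mobile* regions, and subtract the field of the frozen charges from its argument.

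A frame is typical if its conditional probability of atypical $n$ is at most $\sqrt{p_L}$. Atypical frames have total probability at most $\sqrt{p_L}$.

**Proposition 5.** *There is $\chi_*\in[0,\chi]$ with the following property. Take any sequence of typical frames and gradient fields $a,v$, with $\|a\|^2=O(\ln L)$ and $\|v\|=1$. Assume:*

*(i) $B\|\nabla v\|\to0$;*

*(ii) the norm of $v$ on regions of range greater than $K$ vanishes as $L\to\infty$ and then $K\to\infty$.*

*Then $\Phi''(a)[v,v]\to\chi_*$. Moreover, $\|1_X\Phi''(a)v\|\to0$ for any sets $X$ with $\|1_Xv\|\to0$.*

*Proof.* We homogenize (8), following the strategy of Naddaf and Spencer [17].

*The environment.* Choose a root $z$ with probability $|v(z)|^2$, and put $\theta=v(z)/|v(z)|$. By (6) and Cauchy–Schwarz, $n$ remains typical with probability tending to one after the tilt (5). By (i), its law seen from the root tends to $\mu_\infty$, independently of $\theta$.

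By (ii), (10) and locality, the maximal regions converge too, and the frozen ones disappear. The tilt $a$ also disappears locally, since $\|v\|_\infty^2\le C(L^{-1}+\|\nabla v\|)=o(1/B)$.

At a fixed time, $A$ has the law of
$$a+m_{\rm mobile}-\mathcal E_n+P\zeta,$$
with $\zeta$ independent of $n$. This gives local tightness. Tightness in time follows from the forward–backward martingale decomposition for reversible diffusions [18].

In any subsequential limit, conditionally on $\theta$, the field $A_\tau$ is spatially stationary, with finite variance and zero spatial average. For $m$ this follows from (10), ergodicity and charge symmetry. For $\mathcal E_n$ it follows from the second typicality condition.

Taking the divergence and curl of (7) gives local identities that pass to the limit. Hence $A$ solves (7) with $a=0$ and $P$ replaced by $P_\infty$, the projection on stationary divergence-free fields of zero spatial average. By contraction, this solution is a unique function of the geometry and the noise. The limiting environment is therefore unique, ergodic, independent of $\theta$, and invariant under the symmetries of the square.

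*The response.* For a bounded continuous local matrix-valued function $f$ of the environment, let $fv$ denote its translates multiplied pointwise by $v$. Say that $u$ has *profile* $Y\in L^2$ if some such $f$ makes both $\|Y-f\|_{L^2}$ and $\limsup\mathbb E\|u-fv\|^2$ arbitrarily small. The profile of $v$ is the identity.

By (i) and (ii), applying $W''(A_\tau)$ changes the profile to $W''(A_\tau)Y$.

If the mean of $Y$ is scalar, applying $P$ changes it to $P_\infty Y$. To check this, subtract the mean, which is permitted because $Pv=0$. Put $j=(1+\Delta/8)^k$. By ergodicity, $j(fv)$ is small for large $k$. The operator $P(1-j)$ is a finite-range convolution independent of $L$, so by (i) it asymptotically acts on $f$ alone.

Square symmetry makes every mean arising from (8) scalar. Its Neumann series converges geometrically, so $W''(A_0)u_0$ has a profile that does not depend on the sequence. Define $\chi_*$ by its mean. Both conclusions follow by approximating this profile with bounded $f$, and (6) gives $0\le\chi_*\le\chi$. ∎

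**Identification of $\chi_*$.** Let $v$ be the normalized gradient of $\cos(2\pi x_1/L)$. Then
$$1-\epsilon_L^{-1}=\langle(\mathcal E_n,v)^2\rangle.$$
Free clusters and atypical geometries contribute $o(1)$, by (2) and (10). Regions of range $s$ occupy an area fraction $O(s^{-1/2})$, so Proposition 5 applies. It shows that $(m,\Pi v)$ has second moment tending to $\chi_*$.

The remainder $(m,(1-\Pi)v)$ has mean zero given $G$. Each region contributes at most $Cs^4/L^2$, because constant fields are harmonic. Conditional independence given $\xi$ and the Brascamp–Lieb inequality [14] bound its variance by $CL^{-4}\sum_Us_U^8$. By (10), this has mean $O(L^{-2})$. Thus
$$1/\epsilon=1-\chi_*.$$
From now on write $\kappa=\beta/\epsilon$.

**Corollary 6.** *Take a typical frame in which every region of range $s>K_L$ is at least $s^{3/4}$ from $x$ and $y$. Let $q$ consist of charges within $d\in[1,L^{1/4}]$ of these points, with totals $\pm Q\ne0$. Assume $\|q\|_1\le\ln L$ and $H(q)\le2\ln L$. Uniformly for bounded $t$,*
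$$\tfrac12\Phi''(t\mathcal E_q)[\mathcal E_q,\mathcal E_q]
\le\chi\beta H(q)-(\chi-\chi_*)\beta\ln\frac{|x-y|}d+o(\ln L).\tag{11}$$
*For $q=\delta_x-\delta_y$, the left side equals*
$$\chi_*\beta H(q)+o(\ln L).\tag{12}$$

*Proof.* Put $h=\lceil d\ln^5L\rceil$. If $|x-y|\le hL^\delta$, both claims follow from (6) up to $O(\delta\ln L)$. Otherwise write
$$\mathcal E_q=v+w,\qquad v=Qj_h\mathcal E_{\delta_x-\delta_y}.$$
Let $X$ be the $4h$-neighborhood of $\{x,y\}$. The standard Green function estimates give
$$\|v\|^2=2\beta Q^2[\ln(|x-y|/h)+O(1)],$$
$$h\|\nabla v\|+\|1_Xv\|+\|1_{X^c}w\|\le C|Q|.$$
Thus $v/\|v\|$ satisfies (i).

For (ii), bound $|v(z)|^2/Q^2$ by $C(h+|z-x|)^{-2}$ and the analogous term at $y$. Regions of range $s$ farther than $s/4$ from $x$ contribute $O(s^{-1/2}\ln L)$. At most one is closer. It contributes $O(s^{-1/4})$ unless it is within $s^{7/8}$, when it contributes $O(1)$. The last case occurs for only $O(\ln\ln L)$ ranges, since two such ranges $s<s'$ satisfy $s\le Cs'^{7/8}$. This proves (ii).

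Proposition 5 gives $\Phi''[v,v]=\chi_*\|v\|^2+o(\ln L)$. Splitting over $X$ and $X^c$ shows that $\Phi''[v,w]$ and $(v,w)$ are $o(\ln L)$. Applying (6) to $w$ proves (11). For a simple pair, $\|w\|^2=O(\ln\ln L)$, which proves (12). Finally let $\delta\to0$. ∎

## III. RESULTS

### A. Upper bound on the conductivity

We construct a polarization that follows the displacement of charge except when a free cluster is present.

For neutral $q$, let $|q|_*$ be the least length of an integer flow that creates $q$ from the vacuum. Let $Y(q)$ be its vertical displacement. This is unambiguous when $|q|_*<L/2$, because a cycle has displacement in $L\mathbb Z$.

Choose a Lipschitz cutoff $\vartheta$, equal to $1$ below $1/8$ and $0$ above $1/4$. Set
$$\Psi(q)=Y(q)\vartheta(|q|_*/L),\qquad\mathcal P(n)=\sum_{\text{clusters }\rho}\Psi(\rho).$$
The same observation about cycles gives $|\Psi(q)-\Psi(q')|\le C|q-q'|_*$. We use $F=-\mathcal P$ in (1).

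Consider a move and its marked cluster, with $q,\ell,r,D$ as in Lemma 2(b). All other clusters cancel from
$$\omega=\hat y_e-\mathcal P(n^e)+\mathcal P(n).$$
If $\ell$ times the diameter of the marked cluster is below $L/8$, then $\omega$ is the displacement of a cycle shorter than $L$, and vanishes. Otherwise the marked cluster is free and $r\ge L/(8\ell^2)$. In that case,
$$|\omega|\le C\ell^7e^D,\qquad H(q)\ge\ln L+\tfrac c2(D+\ell)-o(\ln L).\tag{13}$$

The energy bound follows from Lemma 2(b). For the bound on $\omega$, remove the longest tree edge. This leaves two halves of diameter at most $d=\ell e^D$. If $r>L^{2/3}$, each bound cluster of $q$ or $q^e$ lies in one half. Their total transport cost is at most $C\ell d$, and the Lipschitz bound handles the free clusters. If $r\le L^{2/3}$, then $L\le C\ell^6$, and $|\omega|\le C\ell L$ suffices.

We claim that each such marked cluster has probability at most
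$$L^{-\kappa+o(1)}e^{-\beta c(D+\ell)/4}.\tag{14}$$
The background $n-q$ has only bound clusters, each at least its range from the marked cluster. Thus (9) applies.

If $D+\ell>(\ln L)/10$ or $H(q)>2\ln L$, the inequality in (9) and (13) prove (14), since $\chi\ll c$. They also handle atypical background geometries.

In the remaining case, the two halves are charged, since neutral halves would be removable. Integrating (11) gives
$$\beta H(q)-\Phi(\mathcal E_q)+\Phi(0)
\ge(1-\chi)\beta H(q)+(\chi-\chi_*)\beta(\ln L-D)-o(\ln L).$$
By (13), this proves (14).

There are $O(L^4)$ choices of endpoints for the longest edge. All other choices are summed using (4), which also absorbs $\omega^2$. Therefore $\mathcal D(-\mathcal P)\le L^{4-\kappa+o(1)}$, and
$$\sigma_L\le L^{2-\kappa+o(1)}.\tag{15}$$

### B. Lower bound on the conductivity

We carry one charge around the torus together with its polarization cloud. Use frames with the signs in large regions frozen. Write $C_K$ for constants depending only on $\beta$ and $K_L$. We choose $K_L$ so slowly increasing that each is at most $\ln\ln L$. Fix $\delta>0$.

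**Paths.** Repeat the construction of regions with radii $4R_i$, using only clusters of range greater than $K_L$. Call these regions *obstacles*, and call sites outside them *allowed*. Corollary 6 applies to all allowed $x,y$.

Let $\varrho(x)$ be the largest range $s$ of a cluster within $4s$ of $x$, or $1$ if there is none. For a bond, take the maximum over its endpoints. By (10), with probability at least $3/4$ there is no free cluster and
$$\sum_x\varrho(x)^7\le CL^2.\tag{16}$$

Take the horizontal coordinate on lattice faces, and make it constant on the faces touching each maximal obstacle. Its differences across bonds define a divergence-free flow $i$ on allowed sites, with
$$\sum_ei_e\hat y_e=L^2,\qquad|i_e|\le C\varrho(e).$$
By Cauchy–Schwarz and (16), every function $f$ on allowed sites satisfies
$$\sum_{e\ \rm allowed}\varrho(e)^{-5}(\hat y_e+\nabla_ef)^2\ge L^2/C.\tag{17}$$
Also, $\sum_{y\ \rm allowed}\varrho(y)^{-5}\ge L^2/C$, since (16) bounds $\varrho$ on at least half the sites.

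**The screened pair.** For a frame $\mathfrak f$ and allowed $x,y$, put $a=-\mathcal E_{\delta_x-\delta_y}$. Let $\nu_{xy}$ be $\mu(\cdot\mid\mathfrak f)$ tilted by $e^{(m,\Pi a)}$. Set $\bar m_{xy}=\mu((m,\Pi a)\mid\mathfrak f)$. For typical frames, (12) gives
$$\ln\mu(e^{t(m,\Pi a)}\mid\mathfrak f)=t\bar m_{xy}+t^2\chi_*\beta H(\delta_x-\delta_y)+o(\ln L).$$
The same formula holds conditionally on a typical geometry $G$, with no linear term. Hence, for each fixed $t$,
$$\mu(1_{\mathfrak f\ \rm typical}\,e^{t\bar m_{xy}}\mid G)\le L^{o(1)}.$$
Taking $t=-5/\delta$ and a union bound shows that $\bar m_{xy}\ge-\delta\ln L$ for all allowed pairs, with probability tending to one.

Only mobile regions containing $x$ or $y$ contribute to $(m,(1-\Pi)a)$, so this quantity is $O(C_K)$. Writing $n_{xy}=n+\delta_x-\delta_y$, we obtain
$$\mu(n_{xy})\ge L^{-2\delta}(1+|x-y|)^{-\kappa}\mu(\mathfrak f)\nu_{xy}(n).\tag{18}$$

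Along any path of at most $C_K$ moves from $n_{xy}$, each conductance $\mu c_0$ is at least $\gamma(n)\mu(n_{xy})$, where
$$\gamma(n)=e^{-C_K(1+\|\mathcal E_n\|_\infty)}.$$
By (2), fields exceeding $(\ln L)^{2/3}$ contribute less than every power of $1/L$ to $\langle\gamma^{-4}\rangle$. The densities of the tilts have polynomially bounded second moments, by (6). Thus, for all but a vanishing fraction of frames,
$$\nu_{xy}(\gamma^{-2})\le L^{o(1)}\quad\text{for all allowed }x,y.\tag{19}$$
Call a frame *good* if (16), (18) and (19) hold. Good frames have probability at least $1/2$.

**Moving the cloud.** Given bounded $F$, put $\omega=\hat y+\nabla F$. Fix a good frame and an allowed $y$, and define
$$g_x(n)=F(n_{xy})+\mathcal P(n),\qquad f(x)=\nu_{xy}(g_x).$$
For an allowed bond $e=(x,x')$,
$$\hat y_e+\nabla_ef=\nu_{xy}(\omega(n_{xy},e))+(\nu_{x'y}-\nu_{xy})(g_{x'}).$$

Let $o_U(n)$ be the largest absolute change in $g_{x'}$ caused by changing signs in the mobile region $U$. Interpolate linearly between the two tilts, obtaining measures $\nu_t$. The tilts differ by a field of bounded norm. By (8), the derivative of $A$ along this interpolation has bounded norm almost surely. Conditional independence given $A$ then gives
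$$\Big|\frac d{dt}\nu_t(g_{x'})\Big|\le C_K\,\nu_t\Big[\Big(\sum_Uo_U^2\Big)^{1/2}\Big].$$
By (6), $d\nu_t/d\nu_{x'y}$ has bounded fourth moment. Cauchy–Schwarz and (19) yield
$$(\hat y_e+\nabla_ef)^2\le L^{o(1)}
\Big\{\nu_{xy}[\gamma\,\omega(n_{xy},e)^2]+\nu_{x'y}\Big[\gamma\sum_Uo_U^2\Big]\Big\}.\tag{20}$$

A sign change in $U$ takes at most $C_K$ moves within $U$. Their total displacement equals the change in $\mathcal P$. The change in $g_{x'}$ is therefore the sum of $\omega$ along these moves.

For any configuration $\hat n$, let $\Gamma(\hat n)$ sum $\mu c_0\omega^2$ over the moves on paths from $\hat n$ of length and spatial diameter at most $C_K$. Each move occurs for at most $C_K$ starting configurations, so
$$\sum_{\hat n}\Gamma(\hat n)\le C_K\mathcal D(F).$$
Multiply (20) by $\mu(\mathfrak f)\varrho(e)^{-5}\varrho(y)^{-5}$, and sum over good frames and allowed $e,y$. Equations (17) and (18) give
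$$L^{4-\kappa-2\delta-o(1)}\le\sum_{\hat n}\Gamma(\hat n)
\sum_{x,y}\Big(\frac{1+|x-y|}L\Big)^\kappa\varrho(x)^{-5}\varrho(y)^{-5}.\tag{21}$$
The inner sum is over representations $\hat n=n_{xy}$ in which $n$ has no free cluster, with $\varrho$ computed in $n$.

**Counting representations.** It remains to bound this inner sum by a constant. Terms with $|x-y|\le L^{0.9}$ or $\max(\varrho(x),\varrho(y))>L^{0.8}$ are each $O(L^{-4})$, because $\kappa\ge40$.

For any other term, start with the set $\{x,y\}$. Repeatedly add clusters of $n$ whose distance from the set is less than their own range. By admissibility, ranges at least double along each chain of additions. Each added cluster therefore lies within four times its range of $x$ or $y$.

The resulting set and the remaining clusters give an admissible partition of $\hat n$. The portions near $x$ and $y$ have charges $+1$ and $-1$. Hence the free cluster of $\hat n$ meets both portions and is contained in their union.

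Fix two points realizing the diameter of that cluster. One is within $4\varrho(x)$ of $x$, and the other is within $4\varrho(y)$ of $y$. These terms thus sum to at most
$$C\Big(\sum_{z\in\mathbb Z^2}(1+|z|)^{-5}\Big)^2<\infty.$$

Equation (21) now gives $\mathcal D(F)\ge L^{4-\kappa-2\delta-o(1)}$, uniformly in $F$. Since $\delta$ is arbitrary,
$$\sigma_L\ge L^{2-\kappa-o(1)}.$$
Together with (15), this proves the Theorem. ∎

## IV. CONCLUSIONS

For the $f=0$ dynamics simulated in [1], we have proved $z=1/(\epsilon T)-2$ on an interval of low temperatures. An unbound pair contributes an entropy factor $L^4$ and a screened Boltzmann factor $L^{-1/\epsilon T}$. Moving its polarization cloud costs no further power of $L$. In the notation of [7], this means $z_0=2$ exactly for this dynamics.

On this interval the finite-size exponent equals neither $2$ nor $1/(2\epsilon T)$. Consequently, the AHNS law for the infinite system and the relation $a=z+1$, with $z$ defined by finite-size scaling, cannot both hold there.

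The proof does not reach $T_{KT}$, although the formula and the universal jump $1/(\epsilon T_{KT})=4$ reproduce the value $z=2$ measured in [1]. It also does not determine the nonlinear response or treat $f=1/2$, where reversing the sign of a cluster is not available.
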